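\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dK}{\delta_{\rm K}(n)}

\title[Embedded $\delta$-stable minimal hypersurfaces]{Rigidity and Curvature Estimates for Embedded Minimal Hypersurfaces under $\delta$-Stability}
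\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete embedded two-sided $\delta$-stable minimal hypersurface in $\R^{n+1}$, $2\le n\le5$, is a hyperplane if $\delta>(n-2)/n$. Nothing is assumed about topology, properness or volume growth. For $n=2$ every $\delta>0$ is allowed, which proves a conjecture of Meeks, P\'erez and Ros. For $3\le n\le5$ the catenoid shows that the range is optimal, and the case $n=5$ is new. We also obtain interior curvature estimates that do not depend on area, and show that a complete embedded minimal surface in $\R^3$ with finite $\delta$-index for some $\delta>0$ has finite total curvature.
\end{abstract}

\maketitle

\section{Introduction}

Colding--Minicozzi \cite{CM} used a weakened form of stability in their study of embedded minimal disks. Let $X:M^n\to\R^{n+1}$ be a two-sided minimal immersion with second fundamental form $A$. For $\delta>0$, it is called \emph{$\delta$-stable} if
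\begin{equation}\label{eq:stability}
\delta\int_M|A|^2\phi^2\le\int_M|\nabla\phi|^2,
\qquad\forall\,\phi\in C_c^\infty(M).
\end{equation}
The value $\delta=1$ gives the usual stability. The stable Bernstein theorem states that a complete two-sided stable minimal immersion is flat for $n\le6$. It is due to do Carmo--Peng \cite{dCP}, Fischer-Colbrie--Schoen \cite{FCS} and Pogorelov \cite{Pog} for $n=2$, to Chodosh--Li \cite{CL} for $n=3$, to Chodosh--Li--Minter--Stryker \cite{CLMS} for $n=4$, to Mazet \cite{Maz} for $n=5$, and to Hong--Li--Wang \cite{HLW26} for $n=6$.

For surfaces, Kawai \cite{Kaw} showed that $\delta>1/8$ is enough. Some positive lower bound is necessary for immersions. Indeed, the universal cover of a nonflat triply periodic minimal surface has bounded curvature and positive bottom of the spectrum, so it is $\delta$-stable for small $\delta$. Meeks--P\'erez--Ros \cite{MPR06} conjectured that no lower bound is needed for embedded surfaces: a complete embedded two-sided minimal surface in a complete flat three-manifold that is $\delta$-stable for some $\delta>0$ should be totally geodesic. They proved this for surfaces of finite genus; see also \cite[Section~1]{HLW24}.

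In higher dimensions the natural threshold is
\[
\dK\coloneqq\frac{n-2}{n},
\]
because the catenoid is $\dK$-stable for $n\ge3$, by Tam--Zhou \cite{TZ}. Hong--Li--Wang \cite[Corollary~1.4]{HLW24} proved that a complete two-sided $\delta$-stable minimal immersion with $n\ge3$ is flat provided that
\begin{equation}\label{eq:HLW}
\delta>\max\Bigl\{\dK,\frac{(n-2)^2}{4(n-1)}\Bigr\}
\quad\text{and}\quad
\sup_{R>0}R^{-n}\operatorname{Vol}\{|X|<R\}<\infty .
\end{equation}
For $n\le5$ the maximum equals $\dK$. For $n=3,4$, Ranieri \cite{Ran} removed the growth condition, using \cite{HLW24} and work of Florit-Simon \cite{FS}. For $n=5$, Cheng--Wei \cite{CW} removed it when $\delta>21/22$. Volume growth estimates for $\delta>0.811\ldots$ are announced in \cite[Section~1.2]{HLW24}, where the optimal value $3/5$ is left open.

In this paper, we prove the conjecture of Meeks--P\'erez--Ros, and we reach the optimal value for embedded hypersurfaces in $\R^6$. Throughout, \emph{embedded} means injectively immersed; properness is not assumed. We begin with the Bernstein theorem.

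\begin{theorem}\label{thm:bernstein}
Let $2\le n\le5$ and $\delta>\dK$. Then every complete connected embedded two-sided $\delta$-stable minimal hypersurface in $\R^{n+1}$ is a hyperplane. More generally, every such hypersurface in a complete flat $(n+1)$-manifold is totally geodesic.
\end{theorem}

Since $\delta_{\rm K}(2)=0$, the case $n=2$ is the conjecture. The range of $\delta$ is optimal in each dimension, and for $n=2$ embeddedness cannot be omitted. The cases $n=3,4$ were known, even for immersions; they are included because the proof for $n=5$ covers them. We do not treat immersed hypersurfaces in $\R^6$, nor the endpoint $\delta=\dK$.

Theorem~\ref{thm:bernstein} follows from a local estimate.

\begin{theorem}\label{thm:estimate}
Let $2\le n\le5$ and $\delta>\dK$. Let $M^n\subset\R^{n+1}$ be an embedded two-sided $\delta$-stable minimal hypersurface, and suppose that the intrinsic ball $B_r(x)$ has compact closure in $M$. Then
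\[
|A|(x)\le C(n,\delta)\,r^{-1}.
\]
\end{theorem}

We next consider surfaces of finite index. The \emph{$\delta$-index} is the supremum of the dimensions of the subspaces of $C_c^\infty(M)$ on which $\int_M|\nabla\phi|^2-\delta|A|^2\phi^2$ is negative definite. For $\delta=1$, the following is a theorem of Fischer-Colbrie \cite{FC}.

\begin{corollary}\label{cor:index}
A complete connected embedded two-sided minimal surface in $\R^3$ with finite $\delta$-index for some $\delta>0$ has finite total curvature.
\end{corollary}

Our starting point is the idea on which Li \cite{Li} bases the rigidity and regularity theory of $\delta$-Simons stable special Lagrangian submanifolds. By the refined Kato inequality, a small power $|A|^\alpha$ is a subsolution of a Schr\"odinger operator with coupling constant $\alpha$. If $\alpha<\delta$, the surplus $\delta-\alpha$ gives a Caccioppoli inequality, and the Michael--Simon inequality then drives a De Giorgi iteration that needs no mass bound. For hypersurfaces, estimates of this type go back to \cite{SSY,Bel,HLW24}. We apply the idea to $|A|$, and also to gradients of harmonic functions, in a situation where the number of sheets tends to infinity. There it shows that the set where the curvature concentrates has negligible capacity per sheet.

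Embeddedness enters on the complement of this set. After removing a bounded number of balls, we show that the complement is $\lambda$-stable with $\lambda$ close to $1$, however small $\delta$ is. This extends the observation of Colding--Minicozzi \cite{CM} that two nearby disjoint sheets of bounded curvature are almost stable, which was used in higher dimensions by Aryan--McWeeney \cite{AM}. In our version the curvature of the second sheet is not controlled. It then suffices to have a proof of the stable Bernstein theorem that tolerates errors of lower order than the volume. For $n=2$ we use Pogorelov's argument. For $3\le n\le5$ we use the weighted identities and the continuation method of \cite{HLW26}.

Section~\ref{sec:curvature} contains the estimates for $|A|^\alpha$. In Section~\ref{sec:embedded}, we prove polynomial volume growth and almost stability for embedded hypersurfaces. The case $n=2$ is completed in Section~\ref{sec:two}, independently of the later sections. In Section~\ref{sec:regularity}, we prove a regularity theorem without area bounds for all $n\ge3$. It is applied to $3\le n\le5$ in Section~\ref{sec:higher}. The weighted inequalities used there are proved in Appendix~\ref{app}.

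\section{Curvature estimates}\label{sec:curvature}

Let $X:M^n\to\R^{n+1}$ be a complete connected minimal immersion with unit normal $\nu$. Distances, balls $B_r(x)$ and neighborhoods $E^r\coloneqq\{\dist(\cdot,E)<r\}$ are intrinsic, and $|E|$ is the volume of $E\subset M$. An open subset of $M$ is $\delta$-stable if \eqref{eq:stability} holds for functions supported in it. The inequality then holds for all $\phi\in\Lip_c(M)$ that vanish outside this subset.

Since $\dv X^\top=n$, the function $r^{-n}|B_r(x)|$ is nondecreasing, and
\begin{equation}\label{eq:poincare}
|B_r(x)|\ge\omega_nr^n,\qquad
\int f^2\le r^2\int|\nabla f|^2\quad\forall\,f\in\Lip_c(B_r(x)).
\end{equation}
For $n\ge3$, the Michael--Simon inequality \cite{MS} gives
\begin{equation}\label{eq:MS}
\Bigl(\int|f|^{\frac{2n}{n-2}}\Bigr)^{\frac{n-2}n}\le C(n)\int|\nabla f|^2,
\qquad\forall\,f\in W_c^{1,2}(M).
\end{equation}
If $u$ is positive and superharmonic near the support of $f$, then testing $\Delta u\le0$ with $f^2/u$ gives
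\begin{equation}\label{eq:hardy}
\int|\nabla\log u|^2f^2\le4\int|\nabla f|^2 .
\end{equation}
The Gauss equation, the Simons identity and the refined Kato inequality \cite{SSY} read
\begin{equation}\label{eq:simons}
\Ric=-A^2\ge-\tfrac{n-1}n|A|^2,\qquad
\tfrac12\Delta|A|^2=|\nabla A|^2-|A|^4,\qquad
|\nabla A|^2\ge\tfrac{n+2}n\bigl|\nabla|A|\bigr|^2 .
\end{equation}
Hence, on $\{A\ne0\}$ and for $\alpha>\dK$,
\begin{equation}\label{eq:power}
\Delta\log|A|\ge-|A|^2-\dK\bigl|\nabla\log|A|\bigr|^2,
\qquad
\Delta|A|^\alpha+\alpha|A|^2|A|^\alpha\ge0 .
\end{equation}

The next two results are intrinsic hypersurface versions of the estimates in \cite[Section~2]{Li}; compare \cite[Section~3]{HLW24}.

\begin{lemma}\label{lem:cacc}
Let $M$ be $\delta$-stable, let $\Omega\subset M$ be open, and let $0<\kappa<\delta$. Suppose that $v\ge0$ is continuous on $\Omega$, and is smooth with $\Delta v+\kappa|A|^2v\ge0$ on $\{v>0\}$. Then, for $k\ge0$ and $\eta\in\Lip_c(\Omega)$,
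\begin{equation}\label{eq:cacc}
\int\bigl|\nabla\bigl((v-k)_+\eta\bigr)\bigr|^2
\le C\int(v-k)_+^2|\nabla\eta|^2+Ck^2\int_{\{k<v<Ck\}}|A|^2\eta^2,
\end{equation}
where $C=C(\kappa,\delta)$.
\end{lemma}

\begin{proof}
Let $k>0$. Testing the differential inequality with $(v-k)_+\eta^2$, we find
\[
\int\bigl|\nabla\bigl((v-k)_+\eta\bigr)\bigr|^2
\le\int(v-k)_+^2|\nabla\eta|^2+\kappa\int|A|^2v(v-k)_+\eta^2 .
\]
Set $\kappa'\coloneqq(\kappa+\delta)/2$. Where $v\ge k\kappa'/(\kappa'-\kappa)$ we have $\kappa v\le\kappa'(v-k)$. By \eqref{eq:stability}, this region contributes to the last term at most $\kappa'/\delta$ times the left hand side. The remaining region gives the last term of \eqref{eq:cacc}. The case $k=0$ follows by letting $k\downarrow0$.
\end{proof}

\begin{proposition}\label{prop:basic}
Let $M$ be $\delta$-stable and let $\dK<\alpha<\min\{\delta,1\}$. There are $C,\eps_0>0$, depending on $n,\delta,\alpha$, such that
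\begin{equation}\label{eq:SSY}
\int_{B_r(x)}|A|^{2+2\alpha}\le Cr^{-2-2\alpha}|B_{2r}(x)|,
\end{equation}
and, if $n\ge3$ and $0<t\le1$,
\begin{equation}\label{eq:epsreg}
\int_{B_1(x)}|A|^{2\alpha}\le\eps_0t^2
\quad\Longrightarrow\quad |A|^\alpha(x)\le t .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:power}, Lemma~\ref{lem:cacc} applies to $v\coloneqq|A|^\alpha$. Taking $k=0$ and the cutoff $\eta^{1+\alpha}$, and using \eqref{eq:stability}, we obtain
\[
\int|A|^{2+2\alpha}\eta^{2+2\alpha}\le C\int|A|^{2\alpha}\eta^{2\alpha}|\nabla\eta|^2 .
\]
H\"older's inequality gives \eqref{eq:SSY}.

For \eqref{eq:epsreg}, let $k_l\coloneqq t(1-2^{-l})$, $r_l\coloneqq\frac12+2^{-l-1}$ and $Y_l\coloneqq t^{-2}\int_{B_{r_l}(x)}(v-k_l)_+^2$. Then $|B_{r_l}(x)\cap\{v>k_{l+1}\}|\le4^{l+1}Y_l$. Use \eqref{eq:cacc} with $k=k_{l+1}$ and a cutoff between the radii $r_{l+1}$ and $r_l$. Since $|A|\le C$ on $\{v<Ck_{l+1}\}$, the right hand side is at most $C4^lt^2Y_l$. By \eqref{eq:MS} and H\"older's inequality,
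\[
Y_{l+1}\le C\bigl(4^lY_l\bigr)^{1+2/n}.
\]
Thus $Y_l\to0$ if $Y_0$ is small, and then $v\le t$ on $B_{1/2}(x)$.
\end{proof}

If $M$ is not flat, we define its \emph{regularity scale} by
\begin{equation}\label{eq:rho}
\rho(x)\coloneqq\min_{y\in M}\bigl(\dist(x,y)+|A|(y)^{-1}\bigr).
\end{equation}
The function $\rho$ is positive and $1$-Lipschitz, and $|A|\le1/\rho$. Interior estimates for minimal graphs give $|\nabla^kA|\le C(n,k)\rho^{-k-1}$. Volume comparison gives $|B_r(x)|\le C(n)r^n$ for $r\le\rho(x)/2$.

\section{Embedded hypersurfaces of bounded curvature}\label{sec:embedded}

In this section $2\le n\le5$, and we use the stable Bernstein theorem in dimension $n$. We also use the following standard fact about nearby sheets, which comes from the Harnack and Schauder estimates for the difference of two minimal graphs.

\begin{enumerate}[label=\textup{(S)}]
\item Let $B_r(x)$ and $B_r(x')$ be relatively compact balls in minimal hypersurfaces, with disjoint images and with $|A|\le1/(8r)$. If $t\coloneqq|X(x)-X(x')|\le c(n)r$, then $B_r(x')$ contains the normal graph of a nowhere vanishing function $w$ on $B_{r/2}(x)$, with $|w|\le Ct$ and $r|\nabla w|+r^2|\nabla^2w|\le C|w|$.
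\end{enumerate}

\begin{definition}\label{def:normalized}
A complete connected embedded two-sided minimal hypersurface with a base point $o$ is \emph{normalized} if $X(o)=0$, $|A|(o)=1$ and $|A|\le2$. On such a hypersurface and on its dilations, we write $d\coloneqq\dist(o,\cdot)$ and $B_r\coloneqq B_r(o)$.
\end{definition}

\begin{lemma}\label{lem:blowup}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item There are $\lambda_0(n)<1$ and $C(n)$ such that $|A|(x)\le C/r$ whenever $B_r(x)$ is a relatively compact $\lambda_0$-stable ball in a two-sided minimal immersion.
\item If Theorem~\ref{thm:estimate} fails for $n$ and $\delta$, then there is a normalized $\delta$-stable hypersurface in $\R^{n+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $r_j|A|(x_j)\to\infty$ on a sequence of balls $B_{r_j}(x_j)$. Rescale at a maximum point of $(r_j-\dist(x_j,\cdot))|A|$. A subsequence converges smoothly, in the pointed sense, to a complete connected two-sided minimal immersion $X:M\to\R^{n+1}$ with $|A|(o)=1$ and $|A|\le2$. Inequalities of the form \eqref{eq:stability} pass to the limit. If (i) fails for a sequence of coefficients tending to $1$, then $M$ is stable and not flat, which is impossible.

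For (ii), we must show that $X$ is injective. Suppose $X(p)=X(p')$ with $p\ne p'$. Small balls about $p$ and $p'$ are limits of disjoint hypersurfaces, so their images coincide by the maximum principle. By analytic continuation, there are two covering maps $\pi,\pi':\widetilde M\to M$ from the universal cover with $X\circ\pi=X\circ\pi'$ and $\pi\ne\pi'$ everywhere. Through $\pi$ and $\pi'$, the approximating hypersurfaces define minimal normal graphs $w_j,w_j'\to0$ over an exhaustion of $\widetilde M$. By embeddedness, $w_j-w_j'$ has no zeros. After normalization at one point, a subsequence converges to a positive Jacobi field on $\widetilde M$. Hence $\widetilde M$ is stable \cite{FCS}, and therefore flat, a contradiction.
\end{proof}

Let $M$ be normalized and let $\overline M$ be the closure of $X(M)$. By the curvature bound and the maximum principle, $\overline M$ is a lamination whose leaves are complete minimal hypersurfaces with $|A|\le2$. Define
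\[
h_\pm(x)\coloneqq\inf\{t>0:X(x)\pm t\nu(x)\in\overline M\}\in[0,\infty].
\]
We first prove that the volume of $M$ grows at most polynomially. For $n=2$, Meeks--Rosenberg \cite{MR} proved cubic growth.

\begin{proposition}\label{prop:polynomial}
There are $c,C,m>0$, depending on $n$, such that every normalized hypersurface satisfies
\begin{equation}\label{eq:polynomial}
h_\pm\ge c(2+d)^{-m},\qquad |B_R|\le CR^m\quad\forall\,R\ge1 .
\end{equation}
\end{proposition}

\begin{proof}
Write $h\coloneqq h_+$; the argument for $h_-$ is the same. Fix a small $\eps=\eps(n)$, and suppose $h(x)<\eps$. By (S), the sheets of $\overline M$ just above $x$ are ordered positive normal graphs over $B_{1/32}(x)$, and $h$ is their infimum. So on this ball either $h\equiv0$, or $h$ is the lowest of these graphs and
\begin{equation}\label{eq:local-harnack}
|\nabla h|\le Ch .
\end{equation}
In particular, $\{h=0\}$ is open and closed. If it were all of $M$, continuation of these sheets by (S) would give positive minimal graphs tending to zero over an exhaustion of $\widetilde M$. As in Lemma~\ref{lem:blowup}, $M$ would be flat. Thus $h>0$.

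The area element of the normal graph of $h$ is $\det(I-hA)\bigl(1+|(I-hA)^{-1}\nabla h|^2\bigr)^{1/2}$. Since $\tr A=0$, its Euler--Lagrange equation on $\{h<\eps\}$ has the form
\begin{equation}\label{eq:graph}
\begin{gathered}
\dv(\mathsf a\nabla h)+\langle\mathsf b,\nabla h\rangle+\mathsf c|A|^2h=0,\\
|\mathsf a-I|+|\mathsf c-1|\le C\eps,\qquad|\mathsf b|\le C|A||\nabla h| .
\end{gathered}
\end{equation}
Testing with $f^2/h$, where $f\in\Lip_c(\{h<\eps\})$, we obtain
\[
\begin{aligned}
(1-C\eps)\int|A|^2f^2
&\le\int2(1+C\eps)|f||\nabla f||\nabla\log h|-(1-C\eps)f^2|\nabla\log h|^2\\
&\le(1+C'\eps)\int|\nabla f|^2 .
\end{aligned}
\]
So $\{h<\eps\}$ is $\lambda_0$-stable if $\eps$ is small.

Let $h(x)<\eps$ and let $B_r(x)$ be the largest ball about $x$ in $\{h<\eps\}$. By Lemma~\ref{lem:blowup}(i), $|A|\le C/(r-\dist(x,\cdot))$ on $B_r(x)$. Since $|A|(o)=1$, this implies $r\le d(x)+C$. It also implies that the Harnack inequality for \eqref{eq:graph} holds with a uniform constant on balls of radius comparable to $r-\dist(x,\cdot)$. Join $x$ to $\{h\ge\eps\}$ by a geodesic of length $r$. Use \eqref{eq:local-harnack} on its final part of length at most one, and cover the rest by $C\log(2+r)$ such balls. We obtain $\eps\le C(2+r)^Ch(x)$, which proves the first inequality in \eqref{eq:polynomial}.

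Now take a maximal $\frac18$-separated subset of $B_R$. By (S) and the bound on $h_\pm$, the images of its points are at mutual Euclidean distance at least $cR^{-m}$. They lie in a Euclidean ball of radius $R$, so their number is at most $CR^{(m+1)(n+1)}$. The second inequality follows after increasing $m$.
\end{proof}

The next proposition assumes no stability. Its point is that the bound on $\#P$ is independent of the dilation factor.

\begin{proposition}\label{prop:sliding}
Let $M$ be any dilation of a normalized hypersurface, and let $0<\theta<1<s$ and $0<\lambda<1$. There is a set $P\subset\{\rho\ge\theta/2\}$ with $\#P\le C(n,\theta,s,\lambda)$ such that
\[
\Omega\coloneqq B_s\cap\{\rho>\theta\}\cap\{\dist(\cdot,P)>\theta/8\}
\]
is $\lambda$-stable.
\end{proposition}

\begin{proof}
Let $\varrho\coloneqq\min\{\rho,\theta\}$ and $\eps\coloneqq(1-\lambda)\theta^2s^{-2}$. For a small $\eta=\eta(n,\eps)>0$, chosen below, let $P$ be a maximal $\theta/16$-separated subset of
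\[
B_{s+1}\cap\{\rho\ge\theta/2\}\cap\{h_+\ge\eta\theta/2\}.
\]
Suppose that distinct $p,p'\in P$ satisfy $\langle\nu(p),\nu(p')\rangle>0$ and $|X(p)-X(p')|\le c\eta\theta$. By (S) with $r=\theta/32$, they lie on almost parallel sheets with the same orientation, and the lower point has $h_+\le Cc\eta\theta$. This is impossible for small $c=c(n)$. Hence $\#P\le C(s/(\eta\theta))^{n+1}$. By maximality,
\begin{equation}\label{eq:small-gap}
h_+<\eta\varrho\quad\text{on }\Omega^{\theta/16}.
\end{equation}

Suppose that $\Omega$ is not $\lambda$-stable. By \eqref{eq:poincare}, some $f\in C_c^\infty(\Omega)$ satisfies
\begin{equation}\label{eq:unstable}
\int|\nabla f|^2+\eps\varrho^{-2}f^2<\int|A|^2f^2 .
\end{equation}
For a large $K=K(n)$, set
\[
\psi\coloneqq\bigl(1-32\dist(\cdot,\Omega)/\theta\bigr)_+,\qquad
U\coloneqq\bigl(\eps+K(1-\psi)\bigr)\varrho^{-2}.
\]
The function $U$ lies between positive constants, and $\psi$ has compact support. So $\int|\nabla\phi|^2+U\phi^2$ has a positive minimizer $\phi\in W^{1,2}(M)$ subject to $\int\psi|A|^2\phi^2=1$. It solves $\Delta\phi=U\phi-\mu\psi|A|^2\phi$, and $0<\mu<1$ by \eqref{eq:unstable}. The coefficients are uniformly Lipschitz at the scale $\varrho$. Using the Harnack and Schauder estimates, we have on all of $M$
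\begin{equation}\label{eq:subsolution}
\Delta\phi+|A|^2\phi\ge\eps\varrho^{-2}\phi,\qquad
\varrho|\nabla\phi|+\varrho^2|\nabla^2\phi|\le C(n)\phi .
\end{equation}
Outside a compact set $\Delta\phi\ge\phi$. Testing with truncations of $e^d\phi$ gives $\int e^d\phi^2<\infty$. As $M$ has bounded curvature, $\phi$ decays exponentially.

Multiply $\phi$ by a constant so that $\max\phi/\varrho=1$, and let $x_0$ be a maximum point. We claim that $x_0\in\Omega^{\theta/16}$. Otherwise, with $r\coloneqq\varrho(x_0)$, we have $\psi=0$, $\phi\le2\phi(x_0)$ and $\Delta\phi\ge\frac K2r^{-2}\phi$ on $B_{r/32}(x_0)$. The function $1+\frac K{4n}r^{-2}|X-X(x_0)|^2$ is a supersolution of the corresponding equation. Comparison gives $\phi(x_0)\le2\phi(x_0)/(1+c(n)K)$, which is false for large $K$. This proves the claim.

Since $\overline M$ is closed and $h_+$ is locally bounded away from zero, $h_+$ is lower semicontinuous. By \eqref{eq:polynomial}, $h_+/\phi\to\infty$ at infinity. Hence $h_+/\phi$ attains a positive minimum $t$ at a point $x_1$. By the claim and \eqref{eq:small-gap}, $t<\eta$. Thus $w\coloneqq t\phi\le\eta\varrho$. By \eqref{eq:subsolution}, the mean curvature of the normal graph of $w$, in the direction of increasing height, is
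\[
\Delta w+|A|^2w+O(\varrho^{-3}w^2)\ge(\eps-C(n)\eta)\varrho^{-2}w>0
\]
if $\eta$ is small. But $w\le h_+$, with equality at $x_1$, so a leaf of $\overline M$ touches this graph from above. Since the leaf is minimal, this is a contradiction.
\end{proof}

We now fix a sequence of dilations of a normalized hypersurface $M$. By \eqref{eq:polynomial}, $R^{-m-1}|B_R|$ attains its maximum over $[j,\infty)$ at some $R_j$. Set
\begin{equation}\label{eq:blowdown}
M_j\coloneqq R_j^{-1}M,\qquad V_j\coloneqq R_j^{-n}|B_{R_j}| .
\end{equation}
On $M_j$ we have $|B_1|=V_j$ and $|B_s|\le s^{m+1}V_j$ for $s\ge1$. By monotonicity, either $V_j\to\infty$, or $\sup_RR^{-n}|B_R|<\infty$ on $M$. If $M$ is $\delta$-stable and $\dK<\alpha<\min\{\delta,1\}$, then \eqref{eq:SSY} gives
\begin{equation}\label{eq:per-sheet}
\int_{B_s}|A|^{2+2\alpha}\le C(s)V_j\quad\text{on }M_j .
\end{equation}
Here and below, constants do not depend on $j$.

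\begin{lemma}\label{lem:cutoff}
Let $p\ge2$. Suppose that $V_j\to\infty$ and that, for each $s$, the hypersurfaces $M_j$ satisfy
\begin{equation}\label{eq:capacity}
\lim_{\theta\downarrow0}\limsup_{j\to\infty}\frac1{V_j}
\Bigl(|B_s\cap\{\rho\le2\theta\}|+\theta^{-p}|B_s\cap\{\theta\le\rho\le2\theta\}|\Bigr)=0 .
\end{equation}
Then there are $s_j\to\infty$, $\lambda_j\to1$ and Lipschitz functions $\chi_j:M_j\to[0,1]$ such that $B_{s_j}\cap\{\chi_j>0\}$ is $\lambda_j$-stable and
\begin{equation}\label{eq:chi}
\int_{B_{s_j}}|\nabla\chi_j|^p+|B_{s_j}\cap\{\chi_j<1\}|=o(V_j).
\end{equation}
\end{lemma}

\begin{proof}
Given $s,\lambda,\theta$, take $P\subset M_j$ from Proposition~\ref{prop:sliding} and set
\[
\chi\coloneqq\min\{1,(\rho/\theta-1)_+\}\cdot\min\{1,(8\dist(\cdot,P)/\theta-1)_+\}.
\]
The second factor contributes at most $C(n,p,\theta,s,\lambda)$ to the left hand side of \eqref{eq:chi}, and this is $o(V_j)$. The contribution of the first factor is controlled by \eqref{eq:capacity}. The lemma follows by a diagonal argument.
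\end{proof}

\section{Rigidity in dimension two}\label{sec:two}

The first inequality in the next lemma is classical; compare \cite{Fia,Pog}.

\begin{lemma}\label{lem:fiala}
Let $M^2$ be a complete connected nonflat minimal surface in $\R^3$. For a finite set $P\subset M$, a point $o\in M$ and $r,s>0$,
\begin{align}
|P^r|&\le\pi r^2\,\#P+\frac14\int_{P^r}|A|^2\bigl(r-\dist(\cdot,P)\bigr)^2,\label{eq:fiala}\\
|B_s(o)\cap\{\rho\le r\}|&\le Cr^2\int_{B_{s+4r}(o)\cap\{|A|\ge1/(2r)\}}|A|^2 .\label{eq:two-sublevel}
\end{align}
\end{lemma}

\begin{proof}
Follow each unit speed geodesic from a point of $P$ up to the last time $T\le r$ at which it realizes the distance to $P$. These segments cover $P^r$ exactly once, up to a null set. The Jacobian along a segment satisfies $J''=\frac12|A|^2J$, $J(0)=0$ and $J'(0)=1$. Hence
\[
\int_0^TJ\,dt=\frac{T^2}2+\frac14\int_0^T(T-t)^2|A|^2J\,dt .
\]
Using $T\le r$ and integrating over all initial directions, we obtain \eqref{eq:fiala}.

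Let $I$ be the integral in \eqref{eq:two-sublevel}. For $x\in B_s(o)$ with $\rho(x)\le r$, let $y$ attain the minimum in \eqref{eq:rho}. Then $\dist(x,y)\le r$ and $\rho(y)=|A|(y)^{-1}\le r$. Since $|\nabla A|\le C\rho^{-2}$, we have $|A|\ge1/(2\rho(y))$ on $B_{c\rho(y)}(y)$ for a universal $c\le1/5$. By \eqref{eq:poincare}, this ball contributes at least $\pi c^2/4$ to $I$. Vitali's covering lemma therefore gives a set $P\subset B_{s+r}(o)$ with $\#P\le CI$ and $B_s(o)\cap\{\rho\le r\}\subset P^{3r}$. By \eqref{eq:fiala},
\[
|P^{3r}|\le Cr^2I+\frac94r^2\int_{P^{3r}}|A|^2\le C'r^2I+\frac9{16}|P^{3r}| .
\]
This proves \eqref{eq:two-sublevel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:estimate} for $n=2$]
By Lemma~\ref{lem:blowup}(ii), it is enough to rule out a normalized $\delta$-stable surface $M$. Fix $0<\alpha<\min\{\delta,1\}$ and consider the sequence \eqref{eq:blowdown}. If $|B_R|\le CR^2$ on $M$, then letting $r\to\infty$ in \eqref{eq:SSY} gives $A\equiv0$. So $V_j\to\infty$.

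By \eqref{eq:two-sublevel} and \eqref{eq:per-sheet}, on $M_j$ we have
\[
|B_s\cap\{\rho\le r\}|\le C(s)r^{2+2\alpha}V_j\qquad\forall\,r\le1 .
\]
Thus \eqref{eq:capacity} holds with $p=2$. Let $\chi_j$ be given by Lemma~\ref{lem:cutoff}. By \eqref{eq:chi}, \eqref{eq:per-sheet} and H\"older's inequality, $\int_{B_1\cap\{\chi_j<1\}}|A|^2=o(V_j)$. Using $\chi_j(1-d)_+$ as a test function for $\lambda_j$-stability, we obtain
\[
\int_{B_1}|A|^2(1-d)^2\le V_j+o(V_j).
\]
Now \eqref{eq:fiala}, with $P=\{o\}$ and $r=1$, gives $V_j\le\pi+\frac14V_j+o(V_j)$. This contradicts $V_j\to\infty$.
\end{proof}

The deduction of Theorem~\ref{thm:bernstein} is the same in all dimensions.

\begin{proof}[Proof of Theorem~\ref{thm:bernstein} from Theorem~\ref{thm:estimate}]
In $\R^{n+1}$, let $r\to\infty$. In a complete flat manifold, take a component of the lift of $M$ to $\R^{n+1}$. It is complete, embedded and two-sided, and it covers $M$. By \cite{FCS}, $\delta$-stability is equivalent to the existence of $u>0$ with $\Delta u+\delta|A|^2u\le0$, so it passes to covers. Hence the lift is a hyperplane.
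\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:index}]
The surface is $\delta$-stable outside a compact set, since otherwise there would be infinitely many negative directions with disjoint supports. Fix a point $o$ and translate so that $X(o)=0$. By Theorem~\ref{thm:estimate}, $\dist(o,\cdot)|A|$ is bounded, and hence so is $|X||A|$. By the quadratic curvature decay theorem of Meeks--P\'erez--Ros \cite{MPR16}, a complete embedded minimal surface in $\R^3$ on which $|X||A|$ is bounded has finite total curvature.
\end{proof}

\section{Regularity without area bounds}\label{sec:regularity}

For $n\ge3$, the integral in \eqref{eq:per-sheet} does not by itself exclude very small necks on every sheet. Moreover, \eqref{eq:epsreg} requires the curvature of all sheets together to be small. In this section we prove the substitute for \eqref{eq:two-sublevel}.

\begin{proposition}\label{prop:measure}
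Let $n\ge3$ and $\delta>\dK$. There is $L=L(n,\delta)\ge1$ such that every complete connected nonflat embedded two-sided $\delta$-stable minimal hypersurface $M^n\subset\R^{n+1}$ satisfies
\begin{equation}\label{eq:measure}
|B_s(o)\cap\{r\le\rho\le2r\}|\le L\,\bigl|B_{s+Lr}(o)\cap\{|A|\ge1/(Lr)\}\bigr|
\end{equation}
for all $o\in M$ and $r,s>0$.
\end{proposition}

Let $M$ be as in the proposition, and let $\Gamma(z)=c_n|z|^{2-n}$ be the fundamental solution of $-\Delta$ in dimension $n$. The function $\Gamma(X-X(x))$ is superharmonic on $M$. Hence the minimal Green function $G(x,y)$ exists, and for all $x,x',y\in M$,
\begin{equation}\label{eq:green}
\begin{gathered}
G(x,y)\le\Gamma(X(y)-X(x)),\qquad
\int_{B_r(x')}G(x,\cdot)\le Cr^2,\\
G(x,y)\le C\dist(x,y)^{2-n}.
\end{gathered}
\end{equation}
Indeed, the first inequality is the maximum principle. For the second, the positive function $\psi\coloneqq r^n(r^2+|X-X(x')|^2)^{(2-n)/2}\le r^2$ satisfies $-\Delta\psi\ge c\mathbf1_{B_r(x')}$. The third follows from the second and the mean value inequality, which is a consequence of \eqref{eq:MS}.

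Fix $q$ with
\[
\frac{n-2}{n-1}<q<\min\Bigl\{1,\frac{n\delta}{n-1}\Bigr\};
\]
in particular $q>1/2$. We apply Lemma~\ref{lem:cacc} to $|\nabla u|^q$ for harmonic $u$. Such test functions were used to count ends in \cite{CSZ,CZ}.

\begin{lemma}\label{lem:harmonic}
Let $E\subset M$ be bounded, $0<\tau\le1$ and $1<\sigma<2$. If $0<u\le1$ is harmonic on $E^\tau$, then
\begin{gather}
\int_Eu^{\sigma-2}|\nabla u|^2+|\nabla u|^\sigma\le C(\sigma)\tau^{-2}\int_{E^\tau}u,\label{eq:low}\\
\int_E\bigl(|A|^2+|\nabla u|^2\bigr)|\nabla u|^{2q}
+\Bigl(\int_E|\nabla u|^{\frac{2qn}{n-2}}\Bigr)^{\frac{n-2}n}
\le C\tau^{-2}\int_{E^\tau}|\nabla u|^{2q}.\label{eq:high}
\end{gather}
\end{lemma}

\begin{proof}
Let $\eta$ be a cutoff between $E$ and $E^\tau$. For \eqref{eq:low}, test $\Delta u=0$ with $u^{\sigma-1}\eta^2$, and use $|\nabla u|^\sigma\le u^{\sigma-2}|\nabla u|^2+u^\sigma$ and $u^\sigma\le u$.

By Bochner's formula, \eqref{eq:simons} and $|\nabla^2u|^2\ge\frac n{n-1}|\nabla|\nabla u||^2$, the function $v\coloneqq|\nabla u|^q$ satisfies $\Delta v+\frac{n-1}nq|A|^2v\ge0$. Since $\frac{n-1}nq<\delta$, Lemma~\ref{lem:cacc} gives $\int|\nabla(v\eta)|^2\le C\int v^2|\nabla\eta|^2$. Now \eqref{eq:high} follows from \eqref{eq:stability}, from \eqref{eq:hardy} applied to $1+u$, and from \eqref{eq:MS}.
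\end{proof}

We next show that a region of bounded volume cannot be attached to the rest of $M$ through a set of small capacity.

\begin{lemma}\label{lem:gap}
For each $\Lambda$ there are $\eps_1,C>0$, depending on $n,\delta,\Lambda$, with the following property. Let $x\in M$, and let $\phi\in W^{1,2}(B_8(x))$ satisfy $0\le\phi\le\min\{1,\Lambda G(x,\cdot)\}$ and
\[
e\coloneqq\int_{B_8(x)}|\nabla\phi|^2+|B_8(x)\cap\{0<\phi<1\}|^{\frac{n-2}n}\le\eps_1 .
\]
Then $|B_4(x)\cap\{\phi\ne c\}|\le Ce^{n/(n-2)}$ for some $c\in\{0,1\}$.
\end{lemma}

\begin{proof}
All balls are centered at $x$. Let $r_l\coloneqq4+2^{2-l}$ and $\phi_0\coloneqq\phi$. Given $\phi_l$ on $B_{r_l}$, define $e_l$ as in the statement, with $B_{r_l}$ in place of $B_8$. Let $u$ be the harmonic function on $B_{r_l}$ with $u-\phi_l\in W_0^{1,2}(B_{r_l})$, and set
\[
\phi_{l+1}\coloneqq\min\{1,(3u-1)_+\}.
\]
By induction and the maximum principle, $\phi_l$ and $u$ lie between $0$ and $\min\{1,3^l\Lambda G(x,\cdot)\}$. Thus $\int u\le C3^l$ by \eqref{eq:green}. Also $\int|\nabla u|^2\le e_l$. Let
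\[
D_l\coloneqq B_{r_l}\cap\bigl(\{0<\phi_l<1\}\cup\{|u-\phi_l|\ge1/4\}\bigr).
\]
By \eqref{eq:MS}, $|D_l|\le Ce_l^{n/(n-2)}$. Outside $D_l$ we have $\phi_{l+1}=\phi_l$ and $u\notin[1/4,3/4]$.

Assume $e_l\le1$, and let $r_{l+1}<r'<r''<r_l$ be equally spaced. For $1<\sigma<2q$, interpolation between \eqref{eq:low} and the energy bound gives
\[
\int_{B_{r''}}|\nabla u|^{2q}\le C^{l+1}e_l^\vartheta,\qquad\vartheta\coloneqq\frac{2q-\sigma}{2-\sigma}<1 .
\]
By \eqref{eq:high} and H\"older's inequality,
\[
\int_{B_{r'}\cap D_l}|\nabla u|^2
\le\bigl(C^{l+1}e_l^\vartheta\bigr)^{1/q}|D_l|^{1-\frac{n-2}{qn}}
\le C^{l+1}e_l^{1+\gamma},\qquad
\gamma\coloneqq\frac2{n-2}-\frac{1-\vartheta}q .
\]
As $\sigma\downarrow1$, $\gamma$ tends to $2\bigl(\frac{n-1}{n-2}-\frac1q\bigr)>0$. Fix $\sigma$ so that $\gamma>0$.

This bounds the energy of $\phi_{l+1}$ on $B_{r_{l+1}}$. Next apply \eqref{eq:MS} to $(\min\{u,1-u\}-1/4)_+\eta$, where $\eta$ is a cutoff between $B_{r_{l+1}}$ and $B_{r'}$. We obtain
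\[
|B_{r_{l+1}}\cap\{1/3<u<2/3\}|^{\frac{n-2}n}\le C^{l+1}\bigl(e_l^{1+\gamma}+|D_l|\bigr).
\]
Since $1+\gamma<n/(n-2)$, it follows that $e_{l+1}\le C^{l+1}e_l^{1+\gamma}$. If $\eps_1$ is small, this implies $e_l\le2^{-l}e$ for all $l$, and so $\sum_l|D_l|\le Ce^{n/(n-2)}$. Hence $\phi_l$ converges almost everywhere on $B_4$ to a function that equals $\phi$ outside $\bigcup_lD_l$. The limit has zero gradient and takes only the values $0$ and $1$. Since $B_4$ is connected, it is constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:measure}]
We claim that there is $K=K(n,\delta)$ such that, for each $x\in M$,
\begin{equation}\label{eq:seen}
\int_{B_{K\rho(x)}(x)\cap\{|A|\ge1/(K\rho(x))\}}G(x,\cdot)\ge\frac{\rho(x)^2}K .
\end{equation}
Integrating \eqref{eq:seen} over $x\in B_s(o)\cap\{r\le\rho\le2r\}$, and using the symmetry of $G$ and the second inequality in \eqref{eq:green}, we then obtain \eqref{eq:measure}.

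Suppose that the claim fails. After rescaling and translating, there is a sequence of hypersurfaces and points $x_j$ with $\rho(x_j)=1$, $X(x_j)=0$ and
\begin{equation}\label{eq:unseen}
\int_{E_j}G\longrightarrow0,\qquad E_j\coloneqq B_j\cap\{|A|\ge1/j\}.
\end{equation}
In this proof, balls are centered at $x_j$, $G\coloneqq G(x_j,\cdot)$ and $\Gamma\coloneqq\Gamma(X)$. We have $|A|\le4$ on $B_{3/4}$, and hence $G\ge c$ on $B_{2/3}$. By \eqref{eq:unseen}, after passing to a subsequence, $B_{1/2}$ converges smoothly to a flat disk. Away from the center, $G$ converges smoothly to $\Gamma-H$, where $H$ is harmonic on the whole disk and $H\ge0$ by \eqref{eq:green}.

We first prove that
\begin{equation}\label{eq:pohozaev-error}
\int_{M\setminus B_{1/8}}|X||A||\nabla G|^2\longrightarrow0\quad\text{as }j\to\infty .
\end{equation}
For $r\ge1/8$, dilate by $1/r$ and let $u\coloneqq c\,r^{n-2}G$ and $E\coloneqq B_2\setminus B_1$. By \eqref{eq:green}, $u\le1$ on $E^{1/2}$ and $\int_{E^{1/2}}u\le C$. By Lemma~\ref{lem:harmonic} with $\sigma=2q$, the left hand sides of \eqref{eq:low} and \eqref{eq:high} are bounded by a constant $C(n,\delta)$. For measurable $F\subset E$, H\"older's inequality then gives
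\[
\int_F|\nabla u|^{2q}\le C\Bigl(\int_Fu\Bigr)^{1-q},\qquad
\int_F|A||\nabla u|^2\le C\Bigl(\int_F|\nabla u|^{4-2q}\Bigr)^{1/2}.
\]
Since $2q<4-2q<2+2q$, interpolation yields $\int_F|A||\nabla u|^2\le C(\int_Fu)^b$ for some $b>0$. With $F=E$, this shows that the annulus $B_{2r}\setminus B_r$ contributes at most $Cr^{2-n}$ to \eqref{eq:pohozaev-error}. For fixed $r$, its part in $E_j$ contributes $o(1)$ by \eqref{eq:unseen}, and the rest contributes $O(1/j)$. Summing over dyadic $r$, we obtain \eqref{eq:pohozaev-error}.

Consider the Pohozaev vector field
\[
W\coloneqq\langle X,\nabla G\rangle\nabla G-\tfrac12|\nabla G|^2X^\top+\tfrac{n-2}2G\nabla G .
\]
Since $\nabla X^\top=I+\langle X,\nu\rangle A$, we have $\dv W=\langle X,\nu\rangle A(\nabla G,\nabla G)$ away from the pole. By \eqref{eq:green} and \eqref{eq:low},
\begin{equation}\label{eq:green-tail}
\int_{B_{2r}\setminus B_r}|\nabla G|^2+r^{-2}G^2\le Cr^{2-n},
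\end{equation}
so integration of $\dv W$ produces no boundary term at infinity. By \eqref{eq:pohozaev-error}, the flux of $W$ through $\partial B_{1/8}$ tends to zero. On the limit disk, the flux of the field associated with $\Gamma-H$ is independent of the radius. Letting the radius tend to zero, we find that it equals $\frac{n-2}2H(0)$. Thus $H(0)=0$, and $H\equiv0$ by the maximum principle.

Let $w\coloneqq G/\Gamma$. We have shown that $w\to1$ smoothly on $B_{1/3}\setminus B_{1/8}$. Moreover, $\dv(\Gamma^2\nabla w)=-G\Delta\Gamma\ge0$ away from the pole. Take a cutoff $\eta$ supported in $\overline B_{2r}\setminus B_{1/8}$ and equal to one on $B_r\setminus B_{1/4}$. Testing with $w\eta^2$, we obtain
\[
\frac12\int\Gamma^2|\nabla w|^2\eta^2\le C\int_{B_{1/4}\setminus B_{1/8}}|\nabla w|+\frac C{r^2}\int_{B_{2r}\setminus B_r}G^2 .
\]
Let $r\to\infty$ and use \eqref{eq:green-tail}. Since $\Gamma\ge c$ on $B_8$, it follows that $\int_{B_8\setminus B_{1/4}}|\nabla w|^2\to0$ as $j\to\infty$.

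By \eqref{eq:green}, $|B_8\cap\{w\ge1/2\}|\le C$. So for each integer $k\ge1$ there is an interval $(t,t+\frac1{4k})\subset(\frac12,\frac34)$ whose preimage under $w$ in $B_8$ has volume at most $C/k$. Define $\phi\coloneqq\min\{1,4k(w-t)_+\}$ outside $B_{1/4}$, and $\phi\coloneqq1$ on $B_{1/4}$. Then $G\ge c$ on $B_8\cap\{\phi>0\}$. If $k=k_j\to\infty$ slowly enough, Lemma~\ref{lem:gap} applies with $e\to0$. As $\phi=1$ on $B_{1/4}$, we conclude that $|B_4\cap\{\phi\ne1\}|\to0$.

Hence $G\ge c$ on $B_4$, outside a set of volume $o(1)$. By \eqref{eq:green} and \eqref{eq:unseen}, $|B_4|\le C$ and $|B_4\cap E_j|\to0$. By \eqref{eq:stability}, $\int_{B_3}|A|^2\le C$. Therefore $\int_{B_3}|A|^{2\alpha}\to0$ for $0<\alpha<1$. Now \eqref{eq:epsreg} gives $\sup_{B_2}|A|\to0$, which contradicts $\rho(x_j)=1$.
\end{proof}

\section{Rigidity in dimensions three through five}\label{sec:higher}

\begin{proof}[Proof of Theorem~\ref{thm:estimate} for $3\le n\le5$]
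By Lemma~\ref{lem:blowup}(ii), we must rule out a normalized $\delta$-stable hypersurface $M$.

Suppose first that $R^{-n}|B_R|$ has a finite limit. Then the extrinsic volume growth is also Euclidean; this is due to Florit-Simon \cite{FS}, and we include a short proof. Testing $\dv X^\top=n$ with $(R-d)_+$ gives $\int_{B_R}|X|\ge n\int_0^R|B_r|\,dr$. Hence
\[
\int_{B_R}(d-|X|)\le R|B_R|-(n+1)\int_0^R|B_r|\,dr=o(R^{n+1}).
\]
The function $d-|X|$ is nonnegative and $2$-Lipschitz, so \eqref{eq:poincare} implies $d-|X|=o(d)$ at infinity. Thus \eqref{eq:HLW} holds, and $M$ is flat by \cite[Corollary~1.4]{HLW24}, a contradiction.

We may therefore assume that $V_j\to\infty$ in \eqref{eq:blowdown}. From now on we work on $M_j$ and pass freely to subsequences. Fix $\dK<\alpha<\alpha'<\min\{\delta,1\}$. By \eqref{eq:measure} and \eqref{eq:per-sheet},
\begin{equation}\label{eq:sublevel}
|B_s\cap\{r\le\rho\le2r\}|\le C(s)r^{2+2\alpha}V_j\qquad\forall\,r\le1 .
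\end{equation}
Summing over dyadic $r$, we see that \eqref{eq:capacity} holds with $p=2$.

\smallskip
\emph{Claim 1. Condition \eqref{eq:capacity} holds with $p=4$.}

Let $\eps\coloneqq\alpha(\alpha-\dK)$. For $k\ge1$, set
\[
v\coloneqq|A|\bigl(1+(|A|/k)^\eps\bigr)^{-(1-\alpha)/\eps}.
\]
Then $v\le|A|$ and $v\le k^{1-\alpha}|A|^\alpha$, and $v\ge c|A|$ on $\{|A|\le k\}$ with $c$ independent of $k$. We have $\log v=\Phi(\log|A|)$, where $\alpha\le\Phi'\le1$ and $\Phi''\ge-\eps/4$. By \eqref{eq:power}, on $\{A\ne0\}$,
\[
\frac{\Delta v}v\ge-\Phi'|A|^2+\bigl(\Phi'(\Phi'-\dK)+\Phi''\bigr)\bigl|\nabla\log|A|\bigr|^2
\ge-|A|^2+\frac\eps2|\nabla\log v|^2 .
\]
Let $\eta$ be a cutoff between $B_s$ and $B_{s+1}$, and let $f\coloneqq v\eta$. Multiplying by $v^2\eta^2$ and integrating, we obtain
\begin{equation}\label{eq:bootstrap}
\Bigl(1+\frac\eps4\Bigr)\int|\nabla f|^2\le\int|A|^2f^2+C\int v^2|\nabla\eta|^2
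\le\int|A|^2f^2+C(s)V_j ,
\end{equation}
where $C(s)$ is independent of $k$. For fixed $k$, both sides are $O(V_j)$ by \eqref{eq:per-sheet}.

Let $\chi_j$ be given by Lemma~\ref{lem:cutoff} with $p=2$. For fixed $t>0$, use $\chi_j\min\{f,t\}$ as a test function for $\lambda_j$-stability. By \eqref{eq:chi} and \eqref{eq:per-sheet},
\[
\int|A|^2\min\{f,t\}^2\le\int|\nabla f|^2+o(V_j).
\]
By \eqref{eq:per-sheet} with the exponent $\alpha'$, $V_j^{-1}\int_{\{f>t\}}|A|^2f^2\to0$ as $t\to\infty$, uniformly in $j$. Hence $\int|A|^2f^2\le\int|\nabla f|^2+o(V_j)$. Together with \eqref{eq:bootstrap}, this gives
\[
\limsup_{j\to\infty}\frac1{V_j}\int_{B_s\cap\{|A|\le k\}}|A|^4\le C(s)\qquad\forall\,k\ge1 .
\]
By \eqref{eq:per-sheet}, we may assume that for each integer $s$ the distribution of $|A|$ on $B_s$, divided by $V_j$, converges weakly to a finite measure on $[0,\infty)$. We have shown that the limit has finite fourth moment. Therefore
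\[
\limsup_{j\to\infty}V_j^{-1}|B_s\cap\{|A|\ge k\}|=o(k^{-4})\quad\text{as }k\to\infty .
\]
Claim 1 now follows from \eqref{eq:measure} and \eqref{eq:sublevel}.

\smallskip
In the rest of the proof, $\chi_j,s_j,\lambda_j$ are given by Lemma~\ref{lem:cutoff} with $p=4$, and $s_0\coloneqq1+L$.

\smallskip
\emph{Claim 2. We have $\int_{B_{s_0}}|A|^4\chi_j^4=o(V_j)$.}

Choose a smooth compact domain between $B_{s_0}$ and $B_{s_0+1}$, and let $u=u_j$ be its capacitary potential. Then $0<u\le1$, the function $u$ is superharmonic and locally Lipschitz, $u=1$ on $B_{s_0}$, and $u$ is harmonic outside $B_{s_0+1}$. It is the Green potential of a measure whose mass, the capacity, is at most $|B_{s_0+2}|\le CV_j$. So $\int_{B_s}u\le Cs^2V_j$ by \eqref{eq:green}. Set $Y\coloneqq-\nabla\log u$ and
\[
\psi_j\coloneqq\chi_j\min\{1,(2-4d/s_j)_+\},\qquad
\phi_j\coloneqq\psi_j\min\{1,(d-s_0-2)_+\}.
\]
By \eqref{eq:chi},
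\begin{equation}\label{eq:outer}
\int u|\nabla\psi_j|^4\le o(V_j)+Cs_j^{-2}V_j=o(V_j).
\end{equation}
Consequently, if $\omega:(0,1]\to[0,1]$ is continuous and $\omega(t)/t$ is bounded, then
\begin{equation}\label{eq:inner}
\limsup_{j\to\infty}\frac1{V_j}\int\omega(u)|\nabla\phi_j|^4\le C,
\end{equation}
with $C$ independent of $\omega$.

Push forward by $u$ the measures with densities
\[
V_j^{-1}\bigl(|A|^4+|Y|^4\bigr)\phi_j^4
\quad\text{and}\quad
V_j^{-1}\bigl(|A|^4+|A|^2|Y|^2\bigr)\phi_j^4 .
\]
Lemma~\ref{lem:weighted} applies for large $j$. By \eqref{eq:large-beta} with $\beta=1$ and \eqref{eq:inner}, we may assume that these measures converge vaguely on $(0,1]$ to measures $m_1$ and $m_2$, with $m_2\le2m_1$ and $\int t\,dm_1<\infty$.

We lower the exponent of $t$ in small steps. For $\tau,b,b'\in(0,1)$, let
\[
\xi(t)\coloneqq\bigl(\min\{1,t/b\}^{\tau/4}-b'\bigr)_+ .
\]
This function vanishes near $0$, and $|t\xi'(t)|\le\tau\min\{1,t/b\}^{\tau/4}$. Take $\phi=\phi_j\xi(u)$ in \eqref{eq:large-beta} if $i=1$ and $\frac38\le\beta\le1$, and in \eqref{eq:small-beta} if $i=2$ and $0\le\beta\le\frac38$. By Young's inequality and \eqref{eq:inner}, in both cases
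\[
\int t^\beta\xi^4\,dm_i\le C\tau^2\int t^\beta\min\{1,t/b\}^\tau\,dm_i+C,
\]
where $C$ is independent of $\beta,\tau,b,b'$. Fix $\tau$ with $C\tau^2\le\frac12$ and $1/(8\tau)\in\mathbb N$. If $\int t^{\beta+\tau}dm_i<\infty$, the integral on the right is finite. We let $b'\downarrow0$, absorb this integral, and then let $b\downarrow0$. This gives $\int t^\beta dm_i<\infty$. After finitely many steps we obtain $\int t^{3/8}dm_1<\infty$, and then $m_2((0,1])<\infty$.

It remains to control the region $B_{s_0+3}$. Let $\phi\coloneqq\chi_j\eta$, where $\eta$ is a cutoff between $B_{s_0+3}$ and $B_{s_0+4}$. By \eqref{eq:small-beta} for a constant harmonic function and Young's inequality,
\[
\int\bigl|\nabla(|A|\phi^2)\bigr|^2\le C\int|\nabla\phi|^4\le CV_j .
\]
So $\int_{B_{s_0+3}}|A|^2|Y|^2\chi_j^4\le CV_j$ by \eqref{eq:hardy}. Since $m_2$ is finite, it follows that
\begin{equation}\label{eq:finite-energy}
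\limsup_{j\to\infty}\frac1{V_j}\int_{\{u\ge t\}}|A|^2|Y|^2\psi_j^4\le C\qquad\forall\,t>0,
\end{equation}
with $C$ independent of $t$.

Finally, for $\ell\ge1$, apply \eqref{eq:small-beta} for a constant harmonic function to $\phi\coloneqq\psi_j(1+\ell^{-1}\log u)_+$. By Young's inequality, for large $j$,
\[
\int_{B_{s_0}}|A|^4\chi_j^4\le\frac C{\ell^2}\int_{\{u\ge e^{-\ell}\}}|A|^2|Y|^2\psi_j^4+Ce^\ell\int u|\nabla\psi_j|^4 .
\]
Divide by $V_j$, let $j\to\infty$, and then let $\ell\to\infty$. By \eqref{eq:outer} and \eqref{eq:finite-energy}, this proves Claim 2.

\smallskip
By Claim 2, \eqref{eq:chi} and \eqref{eq:measure}, we have $|B_1\cap\{r\le\rho\le2r\}|=o(V_j)$ for each fixed $r\le1$. Since $|A|(o)=R_j\ge1$ on $M_j$, we have $\rho\le2$ on $B_1$. Summing over $r=1,\frac12,\frac14,\ldots$, and using \eqref{eq:sublevel} for the tail of the sum, we obtain $V_j=|B_1|=o(V_j)$. This contradiction completes the proof.
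\end{proof}

\appendix

\section{Weighted coefficient calculations}\label{app}

We prove the two inequalities used in Claim 2 of Section~\ref{sec:higher}. The divergence identities, the shifted Hessian $Z$ and the two test functions below are those used for $n=6$ in \cite[Section~3]{HLW26}. For $n\le5$ they cover the whole range $0\le\beta\le1$, by a calculation that can be done by hand.

\begin{lemma}\label{lem:weighted}
There are universal constants $\lambda_1<1$ and $C$ with the following property. Let $M^n\to\R^{n+1}$, $3\le n\le5$, be a two-sided minimal immersion. Let $0\le\phi\in\Lip_c(M)$, and suppose that $\{\phi>0\}$ is $\lambda_1$-stable. Let $u>0$ be harmonic near the support of $\phi$, and set $Y\coloneqq-\nabla\log u$. Then
\begin{align}
\int u^\beta\bigl(|A|^4+|A|^2|Y|^2+|\nabla A|^2\bigr)\phi^4
&\le C\int u^\beta|A|^2\phi^2|\nabla\phi|^2 &&(0\le\beta\le\tfrac38),\label{eq:small-beta}\\
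\int u^\beta\bigl(|A|^4+|Y|^4+|\nabla A|^2+|\nabla Y|^2\bigr)\phi^4
&\le C\int u^\beta|\nabla\phi|^4 &&(\tfrac38\le\beta\le1).\label{eq:large-beta}
\end{align}
\end{lemma}

\begin{proof}
Write $a\coloneqq|A|^2$, $y\coloneqq|Y|$, $S\coloneqq\nabla Y$ and $[F]\coloneqq\int u^\beta F\phi^4$. Then $S$ is symmetric and $\tr S=y^2$. Let $\mathcal N$ and $\mathcal B$ be the integrals on the left and on the right of the inequality to be proved. We use $\simeq$ and $\lesssim$ for relations that hold, for every $\eps>0$, up to an error of at most
\[
\bigl(\eps+C(1-\lambda_1)\bigr)\mathcal N+C_\eps\mathcal B .
\]
It suffices to prove $\mathcal N\lesssim0$.

For each vector field $V$ below, integration of $\dv(u^\beta\phi^4V)$ and Young's inequality give $[\dv V-\beta\langle Y,V\rangle]\simeq0$. With $V=aY$ and $V=\frac12\nabla a$, using \eqref{eq:simons}, we obtain in both cases
\begin{equation}\label{eq:A1}
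[\langle Y,\nabla a\rangle]\simeq-(1-\beta)[ay^2],\qquad
[a^2]\simeq[|\nabla A|^2]+\tfrac{\beta(1-\beta)}2[ay^2].
\end{equation}
Stability for the test function $u^{\beta/2}\phi^2|A|$ gives $[a^2]\lesssim\bigl[|\nabla|A|-\frac\beta2|A|Y|^2\bigr]$. By \eqref{eq:A1}, this means
\[
\bigl[|\nabla A|^2-|\nabla|A||^2\bigr]\lesssim\tfrac{\beta^2}4[ay^2].
\]
Since $|\nabla|A||^2\le\frac57|\nabla A|^2$, it follows that
\begin{equation}\label{eq:A2}
[|\nabla A|^2]\lesssim\tfrac{7\beta^2}8[ay^2],\qquad
[a^2]\lesssim\tfrac{\beta(4+3\beta)}8[ay^2].
\end{equation}

Suppose $0\le\beta\le\frac38$. By \eqref{eq:A1} and \eqref{eq:A2},
\[
0\le\bigl[|\nabla|A|+\tfrac{1-\beta}2|A|Y|^2\bigr]
\lesssim\Bigl(\frac{5\beta^2}8-\frac{(1-\beta)^2}4\Bigr)[ay^2]\le-\frac5{512}[ay^2].
\]
Hence $[ay^2]\lesssim0$, and $\mathcal N\lesssim0$ by \eqref{eq:A2}. This proves \eqref{eq:small-beta}.

Now let $\frac38\le\beta\le1$. We use the vector fields $y^2Y$, $SY-y^2Y$ and $A^2Y-\frac12aY$. Since $\Ric=-A^2$ and $\dv A^2=\frac12\nabla a$, they give
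\begin{equation}\label{eq:A3}
\begin{aligned}
[S(Y,Y)]&\simeq-\tfrac{1-\beta}2[y^4],\\
[|S|^2]&\simeq[|AY|^2]+\tfrac{(1-\beta)(2-\beta)}2[y^4],\\
[\langle A^2,S\rangle]&\simeq\beta[|AY|^2]+\tfrac{1-\beta}2[ay^2].
\end{aligned}
\end{equation}
Extend $A$, $S$ and $Y$ by zero to $TM\oplus\R^{5-n}$, and let $I$ be the identity of this bundle. The tensor
\[
Z\coloneqq S-\frac{3-\beta}8y^2I+\frac{7-5\beta}8Y\otimes Y
\]
is symmetric and trace free. With $c\coloneqq(3\beta-1)(3-\beta)/16\ge1/64$, the relations \eqref{eq:A3} become $[Z(Y,Y)]\simeq0$ and
\begin{gather}
[|AY|^2]\simeq[|Z|^2]+c[y^4],\label{eq:A4}\\
(7+3\beta)[|AY|^2]\simeq8[\langle A^2,Z\rangle]+(3\beta-1)[ay^2].\label{eq:A5}
\end{gather}
Where $y>0$, let $e\coloneqq Y/y$. Then $\nabla y-\frac\beta2yY=Ze-\frac12y^2e$ and $|Ze|^2\le\frac45|Z|^2$. Stability for the test function $u^{\beta/2}\phi^2y$ therefore gives
\begin{equation}\label{eq:A6}
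[ay^2]\lesssim\tfrac45[|Z|^2]+\tfrac14[y^4].
\end{equation}
Eliminate $[y^4]$ and $[|AY|^2]$ from \eqref{eq:A4}--\eqref{eq:A6}. Since $1-\frac{16}5c=\frac15(2-\beta)(4-3\beta)$ and $(3-\beta)(7+3\beta)\ge20$, we obtain
\begin{equation}\label{eq:A7}
p[|Z|^2]+4(3\beta-1)[ay^2]\lesssim8[\langle A^2,Z\rangle],\qquad
p\coloneqq\tfrac15(7+3\beta)(2-\beta)(4-3\beta).
\end{equation}
Each eigenvalue of $A^2$ is at most $\frac45a$, so $|A^2-\frac15aI|^2\le\frac35a^2$. By Young's inequality and \eqref{eq:A2},
\[
8[\langle A^2,Z\rangle]\le\frac{3p}4[|Z|^2]+\frac{64}{5p}[a^2]
\lesssim\frac{3p}4[|Z|^2]+\frac8{\Psi(\beta)}\,\frac{4+3\beta}{7+3\beta}\,(3\beta-1)[ay^2],
\]
where $\Psi(\beta)\coloneqq(2-\beta)(15-9\beta-4/\beta)$. The function $\Psi$ is a product of two positive concave functions on $[\frac38,1]$, so its minimum is attained at an endpoint. As $\Psi(\frac38)=\frac{299}{192}$ and $\Psi(1)=2$, we have $\Psi\ge\frac32$. Also $\frac{4+3\beta}{7+3\beta}\le\frac7{10}$. Substituting into \eqref{eq:A7}, we find
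\[
\frac p4[|Z|^2]+\frac4{15}(3\beta-1)[ay^2]\lesssim0 .
\]
Thus $[|Z|^2]+[ay^2]\lesssim0$. Then $[y^4]\lesssim0$ by \eqref{eq:A4}, and $[a^2]+[|\nabla A|^2]\lesssim0$ by \eqref{eq:A2}. Hence $\mathcal N\lesssim0$, which proves \eqref{eq:large-beta}.
\end{proof}

\section*{On the use of AI}

This paper was written by an AI system. No step of the proofs relies on machine computation.

\end{document}
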